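\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[parfill]{parskip}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\Nc}{N_{\mathtt{c}}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\ch}{ch}
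\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}

\begin{document}

\title{Projective functors and the monodromy filtration}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L$ be a simple holonomic module over a semi-simple complex Lie algebra,
for example a simple Harish-Chandra or Whittaker module, and let $E$ be a finite
dimensional module. We prove that the monodromy filtration defined by the Casimir
element on $E\otimes L$ has semi-simple layers. For regular central characters, we
compute these layers using the Kazhdan-Lusztig basis. This extends Vogan's
semi-simplicity theorem from a single wall to all projective functors, and from
Harish-Chandra modules to all holonomic modules.
\end{abstract}

\maketitle

\section{Introduction and description of the results}\label{s1}

Let $\g$ be a semi-simple finite dimensional complex Lie algebra. Direct summands of the
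functors $E\otimes{}_-$, where $E$ is a finite dimensional $\g$-module, are called
{\em projective functors}. The action of the center of $U(\g)$ on such tensor products was
studied in \cite{Ko}, and the functors themselves were classified in \cite{BG}.
Much less is known about the submodule structure of $E\otimes L$ for a simple module $L$.
In category $\cO$, this structure is central to the work \cite{KM} of Kildetoft and Mazorchuk.
Their classification of parabolic projective functors rests on an estimate for the
Loewy length of translated simple modules, and their last section concerns
endomorphisms of these modules. Both rely on the Koszul grading of $\cO$.

Beyond category $\cO$, the closest earlier results are the following.
\begin{itemize}
\item Let $\theta_s$ be the translation through a single wall. If $\theta_sL\neq0$, then $L$ is
both a submodule and a quotient of $\theta_sL$. For Harish-Chandra modules, Vogan conjectured
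that what remains in the middle is semi-simple, and related this to the Kazhdan-Lusztig
conjecture, see \cite{Vo1}. The proof is geometric, see \cite{LV,Vo2}.
\item The module $E\otimes L$ has an essential socle of finite length if $\g$ is of type $A$,
see \cite{CCM}, or if $L$ is holonomic, see \cite[Theorem~21]{MMM}.
\item For some non-holonomic $L$, the module $E\otimes L$ has infinite length, see \cite{St}.
\end{itemize}
Here a module is {\em holonomic} if its Beilinson-Bernstein localization is.
Irregular singularities are allowed, and no subalgebra is required to act locally finitely.
Simple highest weight, Harish-Chandra and Whittaker modules are all holonomic.

We show that $E\otimes L$ has a canonical filtration with semi-simple layers for every simple
holonomic $L$. Let $\Nc$ be the nilpotent part of the action of the Casimir element
$\mathtt{c}$ on $M=E\otimes L$. There is a unique finite decreasing filtration $F^\bullet M$ such that
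\begin{displaymath}
\Nc F^kM\subset F^{k+2}M\quad\text{ and }\quad
\Nc^k:\gr^{-k}M\overset{\sim}{\longrightarrow}\gr^kM\quad\text{ for }k\geq0,
\end{displaymath}
where the first condition is imposed for all $k\in\ZZ$. It is called the {\em monodromy filtration}.
For a regular central character, the functors $\theta_s$ generate indecomposable
projective functors $\theta_x$ indexed by the integral Weyl group. We write
$\underline{H}_x$ for the Kazhdan-Lusztig basis in the Hecke algebra $\mathcal{H}$ of this group.

\begin{theorem}\label{thm1}
Let $\g$ be of arbitrary type.
\begin{enumerate}[$($i$)$]
\item\label{thm1.1} For every simple holonomic $\g$-module $L$ and every finite dimensional
$\g$-module $E$, all layers $\gr^k(E\otimes L)$ are semi-simple.
\item\label{thm1.2} Consider the free $\ZZ[v,v^{-1}]$-module on the isomorphism classes of simple
holonomic modules with a fixed regular central character. The formula
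\begin{displaymath}
[L]\cdot\underline{H}_x=\sum_{k\in\ZZ}v^k\,[\gr^k(\theta_xL)]
\end{displaymath}
makes it a right $\mathcal{H}$-module.
\end{enumerate}
\end{theorem}

Claim~\eqref{thm1.1} has no regularity or integrality assumptions. For $\theta_sL$, the layer
$\gr^0$ is the middle term from Vogan's conjecture. By claim~\eqref{thm1.2}, these middle terms
determine every layer of every $\theta_xL$. For Harish-Chandra modules, the layers can
therefore be computed from the Lusztig-Vogan polynomials. The Loewy length of $E\otimes L$
is at most $2\dim\n_++1$ for all $E$ and all simple holonomic $L$, see Corollary~\ref{cor}.

For highest weight modules, Theorem~\ref{thm1} is essentially a translation of the relative hard
Lefschetz theorem through Soergel's description of $\cO$, see Proposition~\ref{propHL}.
That description is not available for general holonomic modules. We write $E\otimes L$ as the
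convolution of $L$ with a tilting module, and then realize this tilting module as a summand of
iterated nearby cycles of a {\em semi-simple} $D$-module. Mochizuki's decomposition theorem
\cite{Mo} now transfers the monodromy filtration from the tilting module to $E\otimes L$.

Several ideas come from earlier work. Nearby cycles were used to prove semi-simplicity of Jantzen
layers in \cite{BB3}. Their identification with Jacquet modules is due to Emerton, Nadler and
Vilonen, see \cite{ENV}. Nadler obtained tilting sheaves as limits under a torus flow in \cite{Na};
Proposition~\ref{proptilt} is an algebraic, twisted version of this with a semi-simple starting object.
Projective functors were described by convolution in \cite{BeGi}.

Sections~\ref{s2} and \ref{s3} contain the background on Lie algebras and on $D$-modules,
respectively. The proof of Theorem~\ref{thm1} occupies Section~\ref{s4}. In Section~\ref{s5} we
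derive consequences and return to the setting of \cite{KM}, where we show that endomorphism
algebras of translated simple modules are positively graded.

\section{Preliminaries from Lie theory}\label{s2}

\subsection{Generalities}\label{s2.1}

Fix a triangular decomposition $\g=\n_-\oplus\h\oplus\n_+$ and identify $\h$ with $\h^*$ using
the Killing form. Let $W$ be the Weyl group, $\Lambda$ the weight lattice and $\rho$ the
half-sum of positive roots. Let $G$ be the simply connected group of $\g$, let $B$ be the subgroup
with Lie algebra $\h\oplus\n_+$, and set $X=G/B$.

For $\lambda\in\h^*$, a root $\alpha$ is {\em integral} if $(\lambda,\alpha^\vee)\in\ZZ$.
Reflections in the integral roots generate the integral Weyl group $W_\lambda$. We call $\lambda$
{\em dominant} if $(\lambda,\alpha^\vee)\notin\ZZ_{<0}$, {\em regular} if
$(\lambda,\alpha^\vee)\neq0$, and {\em non-negative} if $(\lambda,\alpha^\vee)\in\mathbb{Q}_{\geq0}$,
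in each case for all positive roots $\alpha$.

\subsection{Monodromy filtrations}\label{s2.2}

A nilpotent endomorphism $N$ of an object $M$ in an abelian category has a monodromy filtration
$F^\bullet(M,N)$, characterized as in Section~\ref{s1}, see \cite[1.6]{De}. Explicitly,
\begin{equation}\label{eq1}
F^k(M,N)=\sum_{a,b\geq0,\ a-b=k}N^a\big(\ker N^{a+b+1}\big).
\end{equation}
It is preserved by exact functors and by rescaling $N$. Given an additive functor $H$
between abelian categories, we say that $(M,N)$ is {\em $H$-strict} if
\begin{displaymath}
F^k(HM,HN)=\im\big(H(F^k(M,N))\to HM\big)\quad\text{ for all }k.
\end{displaymath}
This property passes to direct sums and direct summands of pairs.

\subsection{Localization}\label{s2.3}

We regard twisted $D$-modules on flag varieties as modules over the algebra $D$ of
differential operators on $G$. Left and right translations give commuting Lie algebra
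homomorphisms $\ell,r:\g\to D$.

Let $\bL_\lambda$ be the category of holonomic $D$-modules on which $\ell(\n_+)$ acts locally
nilpotently and $\ell(\h)$ acts locally finitely with generalized weights in $\lambda+\Lambda$.
Whenever $\ell(\h)$ is locally finite, the nilpotent part $N_\nu$ of $\ell(\nu)$, for $\nu\in\h$,
is a $D$-module endomorphism. It vanishes on simple objects.

For $\cA\in\bL_\lambda$ and a dominant $\mu\in\lambda+\Lambda$, let $\Gamma_\mu\cA$ be the
generalized $(\mu-\rho)$-weight space of $\ell(\h)$ in $\cA^{\ell(\n_+)}$. This is a
$\g$-module via $r$. It has the same generalized central character as the simple Verma module
$\delta_\mu$ with highest weight $-\mu-\rho$. If $e_i$ is an orthonormal basis of $\h$,
then the Harish-Chandra homomorphism shows that, on $\Gamma_\mu\cA$,
\begin{equation}\label{eq2}
\Nc=2N_\mu+q,\quad\text{ where }\quad q=\sum_iN_{e_i}^2.
\end{equation}

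From now on, $\lambda$ is dominant and regular, and $T_\lambda^\mu$ is the translation functor
taking $\delta_\lambda$ to $\delta_\mu$. We use the localization theorem in the following
form, see \cite{BB1}, \cite[Section~3.3]{BB3} and \cite[Section~2]{BeGi}.
\begin{itemize}
\item The functor $\Gamma_\mu$ is exact, also without the holonomicity assumption.
It takes a simple object to a simple object or to zero, and $\Gamma_\mu\cong T_\lambda^\mu\Gamma_\lambda$.
\item The functor $\Gamma_\lambda$ is an equivalence from $\bL_\lambda$ to the category of
holonomic $\g$-modules with the corresponding generalized central character.
\end{itemize}
The simple holonomic $\g$-modules are, by definition, the non-zero modules $\Gamma_\mu\cS$ with $\cS$
simple. Replacing $\lambda$ by a dominant $W$-conjugate gives the same class of modules,
since the intertwining functors of \cite{BB2} preserve holonomicity.

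Symmetrically, let $\bR_\kappa$ be the category of holonomic $D$-modules on which $r(\n_+)$ acts
locally nilpotently and $r(\h)$ acts {\em diagonalizably} with weights in $\kappa+\Lambda$.
These are twisted holonomic $D$-modules on $X$. Choose $\kappa$ dominant and regular in its coset.
Then the functor $\Gamma'$ of global sections on $X$, with $\g$ acting via $\ell$, is an
equivalence from all twisted $D$-modules to all $\g$-modules with a fixed central character.

The objects of $\bR_\kappa$ on which $\ell(\n_+)$ is locally nilpotent form a highest weight
category. Its standard and costandard objects are the $!$- and $*$-extensions of rank one
connections on Schubert cells, and $\Gamma'$ identifies standard objects with Verma modules.
An object is {\em tilting} if it has both a standard and a costandard flag. Taking supports
gives a bijection between indecomposable tilting objects and Schubert varieties, see \cite{BBM}.

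\subsection{Projective functors}\label{s2.4}

For a simple reflection $s\in W_\lambda$, let $\theta_s$ be the translation through the $s$-wall.
By the classification in \cite{BG}, on modules with the central character of $\delta_\lambda$,
every indecomposable projective functor is a summand of a functor
\begin{equation}\label{eq3}
\theta=T_\lambda^\mu\theta_{s_k}\cdots\theta_{s_1},\quad\text{ with }\mu\in\lambda+\Lambda\text{ dominant}.
\end{equation}
On such modules, all natural transformations from $E\otimes{}_-$ to $E'\otimes{}_-$ are given by
elements of $(\Hom(E,E')\otimes U(\g))^G$.

Let $\cO_\mu$ be the indecomposable block of $\cO$ containing $\delta_\mu$. The equivalence
$\Gamma_\lambda^{-1}$ embeds $\cO_\lambda$ into $\bL_\lambda\cap\bR_{-\lambda}$. It takes Verma
and dual Verma modules to standard and costandard objects. Hence
$\theta\delta_\lambda\cong\Gamma_\mu\cT$ for a tilting object $\cT\in\bL_\lambda\cap\bR_{-\lambda}$.

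\subsection{Hard Lefschetz in category $\cO$}\label{s2.5}

Let $C$ be the coinvariant algebra of $W_\lambda$ acting on $S(\h)$, and let $C^\mu$ be the
invariants in $C$ of the stabilizer of $\mu$. Choose a semi-simple group $G'$ with Weyl group
$W_\lambda$. We have $C=H^*(Y)$ and $C^\mu=H^*(Y_\mu)$, where $Y$ is the flag variety of $G'$
and $p:Y\to Y_\mu$ is the projection to a partial flag variety. The class of $\mu$ in $C$ equals that of
its orthogonal projection $\overline{\mu}$ to the span of the integral roots. The weight
$\overline{\mu}$ is rational and, up to sign, its class is ample on $Y_\mu$.

We recall Soergel's description of $\cO_\mu$, see \cite{So1} and \cite[Section~3]{BGS}.
The center of $U(\g)$ acts on $\cO_\mu$ through $C^\mu$, where an invariant polynomial acts by
substituting $N_\nu$ for $\nu$. The category of projectives in $\cO_\mu$ is equivalent to the
category of semi-simple Schubert constructible complexes on $Y_\mu$, with morphisms of all degrees.
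Under this equivalence, $C^\mu$ acts by the cup product, and translations onto and out of walls
become $p_*$ and $p^*$. The cohomological degree makes the basic algebra of $\cO_\mu$
{\em positively graded}, that is, non-negatively graded with semi-simple degree zero part.

\begin{proposition}\label{propHL}
Let $L\in\cO_\lambda$ be simple and $\theta$ as in \eqref{eq3}. Then $V=\theta L$ has a graded
lift with $F^k(V,N_\mu)=V_{\geq k}$. In particular, this filtration has semi-simple layers
and $qF^k(V,N_\mu)\subset F^{k+4}(V,N_\mu)$.
\end{proposition}

\begin{proof}
View modules as contravariant functors on projectives. Then $L$ sends a complex to the dual of the
multiplicity space of a fixed simple perverse sheaf $\mathcal{I}$ in its total perverse cohomology.
The module $V$ is the composition of this functor with the adjoint of $\theta$.

That adjoint is an integral transform whose kernel on $Y_\mu\times Y$ is the direct image of the constant
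sheaf under a $G'$-equivariant map from a smooth projective variety. By the decomposition theorem, the
kernel is a sum of shifts of equivariant simple perverse sheaves $\cQ$. Accordingly, $V$ is a sum of
graded modules $V_\cQ$. The value of $V_\cQ$ at $\cC$ is dual to the multiplicity space of $\mathcal{I}$ in
\begin{displaymath}
{}^pH^*\,\mathrm{pr}_{2*}\big(\mathrm{pr}_1^*\cC\otimes\cQ\,[-\dim Y_\mu]\big).
\end{displaymath}
By equivariance, $\cQ$ is, locally over $Y_\mu$, pulled back from the fiber. Hence the complex in
parentheses is simple perverse whenever $\cC$ is. The relative hard Lefschetz theorem
\cite[6.2.10]{BBD} for $\mathrm{pr}_2$ shows that $N_\mu^k$ maps $V_{-k}$ isomorphically onto $V_k$.
This proves the first claim. The rest follows as the algebra is positively graded and $q$ has degree $4$.
\end{proof}

\section{Preliminaries from $D$-module theory}\label{s3}

\subsection{The decomposition theorem}\label{s3.1}

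All $D$-modules are algebraic. We write $f_+$ for the direct image and $\DD$ for the duality.
Our main external tool is the following result, conjectured by Kashiwara and proved in
\cite[Section~19.4]{Mo}.

\begin{theorem}[Mochizuki]\label{thmMo}
Let $f$ be a projective morphism of smooth complex varieties and $\cM$ a semi-simple holonomic
$D$-module on its source. Then $f_+\cM$ is the direct sum of its shifted cohomology modules,
and these are semi-simple.
\end{theorem}

\subsection{Convolution}\label{s3.2}

Fix a simple object $\cS\in\bL_\lambda$. For $\cA\in\bR_{-\lambda}$, the module $\cA\boxtimes\cS$
is equivariant for the action $b\cdot(g,y)=(gb^{-1},by)$ of $B$. It descends to a module
$\cA\,\widetilde{\boxtimes}\,\cS$ on $G\times^BG$. The multiplication $m:G\times^BG\to G$ is
projective, and we set
\begin{displaymath}
\cA*\cS=H^0m_+(\cA\,\widetilde{\boxtimes}\,\cS).
\end{displaymath}
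By Theorem~\ref{thmMo}, this module is semi-simple whenever $\cA$ is.

\begin{lemma}\label{lemconv}
There is a half exact functor $\Phi$ from modules in $\cO$ with weights in $-\lambda+\Lambda$
to $\g$-modules with the following properties.
\begin{enumerate}[$($i$)$]
\item\label{conv1} There are natural isomorphisms $\Phi(E\otimes V)\cong E\otimes\Phi(V)$, compatible with
the elements of $(\Hom(E,E')\otimes U(\g))^G$. In particular, $\Phi$ commutes with the
center of $U(\g)$ and with projective functors.
\item\label{conv2} For dominant $\mu\in\lambda+\Lambda$, we have
$\Phi(\Gamma_\mu\cA)\cong\Gamma_\mu(\cA*\cS)$, naturally in $\cA\in\bL_\lambda\cap\bR_{-\lambda}$.
\item\label{conv3} We have $\Phi(\delta_\lambda)\cong\Gamma_\lambda\cS$.
\end{enumerate}
\end{lemma}

\begin{proof}
Make $V\otimes\cS$ a $D$-module by letting functions act on $\cS$ and $\ell(\g)$ act diagonally.
Let $\xi\in\g$ act as the $\g$-valued function $y\mapsto\mathrm{Ad}_y\xi$, viewed as an element
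of $\g\otimes\CC[G]$. These two actions commute. The action of $\ell(\h\oplus\n_+)$ integrates to $B$,
so we obtain a $D$-module on $B\backslash G$ with a commuting action of $\g$. Define $\Phi(V)$
as $H^0$ of its direct image to a point. This functor is half exact.

The action of $y^{-1}\in G$ on $E$ defines a $\CC[G]$-linear automorphism of $E\otimes V\otimes\cS$.
After conjugating by it, $\ell(\g)$ acts trivially on the factor $E$, while $\g$ acts on that factor in
the original way. This gives the isomorphism in \eqref{conv1}. The compatibility holds since
$(\mathrm{Ad}_{y}^{-1}\otimes1)u=(1\otimes\mathrm{Ad}_y)u$ for an invariant $u$.

For \eqref{conv2}, use the coordinates $(gy,y)$ on $G\times G$, in which $m$ is the first
projection. In these coordinates, the fields $\ell(\xi)$ and $r(\xi)$ of the first variable
act on $\cA\otimes\cS$ as $\ell(\xi)$ and $r(\mathrm{Ad}_y\xi)$ on $\cA$. The field $\ell(\xi)$ of the second
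variable acts as $r(\xi)\otimes1+1\otimes\ell(\xi)$. Thus $\Gamma_\mu$, applied in the first
variable, produces the module $\Gamma_\mu\cA\otimes\cS$ defined above. As $\Gamma_\mu$ is exact, it
commutes with the cohomology of the \v{C}ech-de Rham complex along $B\backslash G$.

Finally, $\Gamma_\lambda^{-1}\delta_\lambda$ is the twisted delta module of the base point of $X$.
It is the unit for convolution, so \eqref{conv3} follows from \eqref{conv2}.
\end{proof}

\subsection{Nearby cycles}\label{s3.3}

Let $Z$ be a smooth variety and $z$ the coordinate on $\CC^*$. For a holonomic module $\cM$ on
$Z\times\CC^*$, let $\Psi\cM=\bigoplus_{\alpha\in\CC/\ZZ}\Psi_\alpha\cM$ be its nearby cycles at
$z=0$, defined using the Kashiwara-Malgrange filtration. Denote by $N$ the nilpotent part of
$z\partial_z$ on $\Psi\cM$. The functor $\Psi$ is exact. It commutes with duality, smooth pullback,
external products and projective direct images, see \cite{MM}.

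Suppose that $\cM^0\subset\cM$ is a coherent $D_Z[z]\langle z\partial_z\rangle$-submodule with
$\cM=\bigcup_kz^k\cM^0$. Then $\cM^0$ lies between two terms of the Kashiwara-Malgrange filtration.
Consequently, a non-zero polynomial in $z\partial_z$ annihilates $\cM^0/z\cM^0$, and
$\Psi_\alpha\cM$ is the generalized $\alpha$-eigenspace of $z\partial_z$ in $\cM/z^k\cM^0$ for $k\gg0$.

For Hodge modules, the next statement is a part of Saito's proof of the direct image theorem, see
\cite[Section~5.3]{Sa}. We deduce the version we need from Theorem~\ref{thmMo}.

\begin{proposition}\label{propstrict}
Let $f:Z\to Z'$ be a projective morphism of smooth varieties and $H=H^0f_+$. If $\cM$ is a
semi-simple holonomic module on $Z\times\CC^*$, then $(\Psi\cM,N)$ is $H$-strict.
\end{proposition}

\begin{proof}
Set $\cN=\Psi\cM$. We first show that
\begin{equation}\label{eq4}
H(\ker N^a)\to\ker\big((HN)^a:H\cN\to H\cN\big)\quad\text{ is surjective for all }a\geq1.
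\end{equation}
Let $a=1$. Twisting by $z^\alpha$ reduces us to the summand $\Psi_0$. Let $i$ and $j$ be the
inclusions of the loci $z=0$ and $z\neq0$. The natural map $i^*[-1]\to\Psi_0j^*$ commutes with $f_+$.
On an intermediate extension, it is the inclusion of $\ker N$. By Theorem~\ref{thmMo}, the module
$j_{!*}H\cM$ is a summand of $f_+j_{!*}\cM$. So the image of $H(\ker N)$ contains
$i^*j_{!*}H\cM[-1]$, which is the kernel of $N$ on $\Psi_0H\cM=H\Psi_0\cM$.

For general $a$, consider the connection $\mathcal{E}$ on $\CC^*$ given by the operator $(z\partial_z)^a-z$.
It is simple, having rank $a$ and slope $1/a$ at infinity. At $0$ it has a logarithmic pole
whose residue is a single nilpotent Jordan block.

The module $\cM\otimes\mathcal{E}$ is again semi-simple. Indeed, a simple summand of $\cM$ is the
intermediate extension of a simple connection on a smooth subvariety. The pullback of
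$\mathcal{E}$ to this subvariety is semi-simple. Tensor products of semi-simple connections are
semi-simple by Chevalley's theorem, and tensoring with $\mathcal{E}$ commutes with intermediate extension.

Now $\Psi(\cM\otimes\mathcal{E})\cong\cN\otimes\CC[t]/(t^a)$, with the nilpotent operator $N+t$.
Taking the coefficient of $t^{a-1}$ identifies $\ker(N+t)$ with $\ker N^a$, both for $\cN$ and
for $H\cN$. Hence \eqref{eq4} follows from the case $a=1$ for $\cM\otimes\mathcal{E}$.

Formulae \eqref{eq1} and \eqref{eq4} give $F^k(H\cN)\subset\im H(F^k\cN)$. Apply this to
$\DD\cM$ and the index $1-k$, and use $F^{1-k}\DD\cN=\DD(\cN/F^k\cN)$. Dualizing back yields
\begin{displaymath}
\ker\big(H\cN\to H(\cN/F^k\cN)\big)\subset F^k(H\cN).
\end{displaymath}
The left hand side is $\im H(F^k\cN)$, which proves the opposite inclusion.
\end{proof}

\section{Proof of Theorem~\ref{thm1}}\label{s4}

\subsection{Jacquet functors}\label{s4.1}

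Let $\nu$ be a non-negative cocharacter of the maximal torus, identified with its derivative in $\h$.
Define $a_\nu:G\times\CC^*\to G$ by $a_\nu(g,z)=\nu(z)g$ and set $\Psi_\nu=\Psi\circ a_\nu^*$.
This functor is exact, preserves $\bR_\kappa$ and commutes with duality. Since $m$ is
equivariant for left translations, Subsection~\ref{s3.3} gives a natural isomorphism
\begin{equation}\label{eq5}
\Psi_\nu(\cA*\cS)\cong(\Psi_\nu\cA)*\cS.
\end{equation}
Fix also a {\em regular} non-negative cocharacter $\sigma$. The proof of the next lemma starts with the
computation of \cite{ENV}. We have to allow singular $\nu$ in order to treat singular central characters.

\begin{lemma}\label{lemjac}
Let $\cA\in\bR_\kappa$ be such that $M=\Gamma'\cA$ is finitely generated over $U(\n_-)$.
\begin{enumerate}[$($i$)$]
\item\label{jac1} There is an isomorphism $\Psi_\sigma\Psi_\nu\cA\cong\Psi_\sigma\cA$ which takes
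$\Psi_\sigma(N)$ to $-N_\nu$.
\item\label{jac2} If $H_1(\n_-,M)=0$, then $\Psi_\sigma\cA$ has a standard flag.
\end{enumerate}
\end{lemma}

\begin{proof}
Grade $\g$ by the eigenvalues of $h=-\nu$, and let $\mathfrak{u}=\g_{>0}\subset\n_-$. Set
$M^k=U(\mathfrak{u})_{\geq k}M$. The PBW theorem gives $\g_iM^k\subset M^{k+i}$.

The module $a_\nu^*\cA$ corresponds to $M[z,z^{-1}]$, where $\xi\in\g_i$ acts as $z^{-i}\xi$
and $z\partial_z$ acts as $z\frac{d}{dz}+h$. The subspace $\bigoplus_iz^iM^{-i}$ is stable under
these operators. It is generated over $U(\g)[z]$ by any set of generators of $M$ over $U(\n_-)$.
So it can serve as $\cM^0$ in Subsection~\ref{s3.3}. We obtain a non-zero polynomial $b$ such that
$b(h-k)$ annihilates $M^k/M^{k+1}$ for all $k$, and an isomorphism
\begin{displaymath}
\Gamma'\Psi_\nu\cA\cong J_\nu M:=\bigoplus_{\beta\in\CC}\varprojlim_k\,(M/M^k)_\beta.
\end{displaymath}
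Here the subscript denotes the generalized eigenspace of $h$, and $N$ becomes the nilpotent part of $h$.

The map $J_\nu M\to M/M^n$ is surjective, and it is bijective on a given generalized eigenspace for
$n\gg0$. Looking at one eigenspace at a time, we deduce two facts. First,
\begin{equation}\label{eq6}
J_\nu M/U(\mathfrak{u})_{\geq k}J_\nu M\cong M/M^k.
\end{equation}
Second, an $h$-stable subspace of $J_\nu M$ generates $J_\nu M$ over $U(\n_-)$ as soon as its image
generates $M/M^1$. In particular, $J_\nu M$ is finitely generated over $U(\n_-)$.

Every term of the filtration of $M$ defined by $\sigma$ contains $M^k$ for $k\gg0$, and similarly
for $J_\nu M$. The isomorphisms \eqref{eq6} are compatible with the action of $\g$ on the two
inverse systems. They therefore induce $J_\sigma J_\nu M\cong J_\sigma M$. On every quotient involved,
$N$ induces the nilpotent part of $h=-\nu$. This proves \eqref{jac1}.

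For \eqref{jac2}, take $\nu=\sigma$, so that $\mathfrak{u}=\n_-$. Put $U=U(\n_-)$ and
$d=\dim M/\n_-M$. As $H_1(\n_-,M)=0$, the functor ${}_-\otimes_UM$ is exact on finite
iterated extensions of the trivial module. Hence $\dim M/M^k=d\dim U/U_{\geq k}$.
Any $d$ generalized weight vectors lifting a basis of $M/\n_-M$ define a surjection $U^d\to J_\sigma M$.
By \eqref{eq6}, its kernel lies in $U_{\geq k}^{\oplus d}$ for every $k$. So these vectors
form a $U$-basis.

Choose an eigenvalue of $h$ on $J_\sigma M$ with minimal real part. Its generalized eigenspace is finite
dimensional, is killed by $\n_+$ and meets $\n_-J_\sigma M$ trivially. An $\h$-eigenvector in it is
thus a member of a basis as above. It generates a Verma submodule with $U$-free quotient.
Induction on $d$ gives a Verma flag.
\end{proof}

\subsection{Tilting objects as limits of semi-simple ones}\label{s4.2}

Let $\Sigma\subset T^*X$ be the union of the conormal bundles to the opposite Schubert cells.
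We call $\cK\in\bR_\kappa$ {\em generic} if
\begin{enumerate}[(a)]
\item\label{ga} its characteristic variety meets $\Sigma$ only in the zero section;
\item\label{gb} it is both the $!$- and the $*$-extension of its restriction to some affine open subset of $X$.
\end{enumerate}
Both conditions are preserved by duality.

\begin{lemma}\label{lemgen}
If $\cK$ is generic, then $M=\Gamma'\cK$ is finitely generated over $U(\n_-)$ and
$H_1(\n_-,M)=0$. Consequently, $\Psi_\sigma\cK$ is tilting.
\end{lemma}

\begin{proof}
The variety $\Sigma$ is the preimage of $\n_-^\perp$ under the proper moment map $T^*X\to\g^*$.
By \eqref{ga}, the associated variety of $M$ meets $\n_-^\perp$ only in $0$. Hence the associated
graded module of $M$ is finitely generated over $S(\n_-)$, which gives the first claim.

Let $\mathcal{D}$ be the relevant sheaf of twisted differential operators on $X$. The codimension of
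$\Sigma$ is $\dim\n_-$, so the symbols of a basis of $\n_-$ form a regular sequence. Therefore the
Koszul complex $\bigwedge^\bullet\n_-\otimes\mathcal{D}$ resolves the right module
$\cG=\mathcal{D}/\n_-\mathcal{D}$, which is holonomic with characteristic variety $\Sigma$.
Since $\cK$ has no higher sheaf cohomology,
\begin{displaymath}
H_i(\n_-,M)\cong H^{-i}\big(X,\cG\otimes^{\mathbb{L}}_{\mathcal{D}}\cK\big)
\cong H^{-i}\pi_+\big(\cG\otimes^{\mathbb{L}}_{\cO_X}\cK\big).
\end{displaymath}
Here $\pi$ is the map from $X$ to a point, and the twists cancel in the last tensor product.

By \eqref{ga}, that product is non-characteristic. So it is concentrated in degree zero and its dual is
$\DD\cG\otimes\DD\cK$, see \cite[Sections~2.4 and 2.7]{HTT}. By \eqref{gb}, this dual is a
$*$-extension from an affine open set, and thus its direct image lies in non-positive degrees.
By duality, $\pi_+(\cG\otimes\cK)$ lies in non-negative degrees. Hence $H_1(\n_-,M)=0$.

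Lemma~\ref{lemjac}\eqref{jac2}, applied to $\cK$ and to $\DD\cK$, gives the last claim.
\end{proof}

\begin{proposition}\label{proptilt}
Every indecomposable tilting object of $\bR_\kappa$ is a direct summand of $\Psi_\sigma\cK$ for
some semi-simple generic $\cK\in\bR_\kappa$.
\end{proposition}

\begin{proof}
Let $d$ be the dimension of the support in $X$ of the given object. Write $\kappa=\sum_ia_i\lambda_i$ with
regular dominant $\lambda_i\in\Lambda$ and $a_i\in\CC\setminus\ZZ$. This is possible since such
weights span $\h^*$ and may be repeated. Choose general sections $f_i$ of the corresponding very
ample line bundles, with zero divisors $D_i$. Choose also a general $d$-dimensional complete
intersection $Z\subset X$ of very ample divisors. By Bertini's theorem, all these divisors meet
each other and every opposite Schubert cell transversally.

The multivalued function $\prod_if_i^{a_i}$ defines a twisted rank one connection on the affine
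variety $X^\circ=X\setminus\bigcup_iD_i$. Let $\cK$ be the direct image in $X$ of its restriction
to $Z\cap X^\circ$. The $D_i$ cut out a normal crossing divisor on $Z$ and no $a_i$ is an integer.
So the $!$- and $*$-extensions agree, and $\cK$ is semi-simple. Its characteristic variety is the union
of the conormal bundles to the varieties $Z\cap\bigcap_{i\in I}D_i$. By transversality, $\cK$ is generic.

The support of $\Psi_\sigma\cK$ is the support $Z_0$ of the limit of the cycles $\nu_z(Z)$ as
$z\to0$, where $\nu_z$ is the translation by $\sigma(z)^{-1}$. Indeed, one inclusion is clear.
For the other, normalize the closure of the family $\nu_z(Z)$. Over a general point of a component of
$Z_0$, we get a rank one connection with a regular singularity along a smooth divisor. It has
non-zero nearby cycles, and $\Psi$ commutes with finite direct images.

By Lemma~\ref{lemgen}, the object $\Psi_\sigma\cK$ is tilting, so $Z_0$ is a union of
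$d$-dimensional Schubert varieties. The limit cycle is homologous to $Z$. By ampleness, $Z$ has
positive intersection number with every opposite Schubert variety of codimension $d$. Hence
{\em every} $d$-dimensional Schubert variety is an irreducible component of $Z_0$, and is therefore the support
of an indecomposable summand of $\Psi_\sigma\cK$.
\end{proof}

\begin{proposition}\label{propkey}
Let $\cS\in\bL_\lambda$ be simple, $\cT\in\bL_\lambda\cap\bR_{-\lambda}$ tilting and
$\nu\in\h$ non-negative. Then $(\cT,N_\nu)$ is strict for the functor ${}_-*\cS$.
\end{proposition}

\begin{proof}
We may assume that $\cT$ is indecomposable and, after rescaling, that $\nu$ is a cocharacter. Take $\cK$ from
Proposition~\ref{proptilt}. The module $a_\nu^*\cK\,\widetilde{\boxtimes}\,\cS$ is semi-simple.
Proposition~\ref{propstrict}, applied to this module and to $m$, shows that $(\Psi_\nu\cK,N)$ is
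strict for ${}_-*\cS$. By exactness of $\Psi_\sigma$ and \eqref{eq5}, so is
$(\Psi_\sigma\Psi_\nu\cK,\Psi_\sigma(N))$. By Lemmata~\ref{lemgen} and \ref{lemjac}\eqref{jac1},
this pair is isomorphic to $(\Psi_\sigma\cK,-N_\nu)$. As $N_\nu$ commutes with all homomorphisms,
$(\cT,-N_\nu)$ is a summand of it.
\end{proof}

\subsection{Proof of Theorem~\ref{thm1}\eqref{thm1.1}}\label{s4.3}

A simple holonomic module with a singular central character is a translate of one with a
regular central character. We may therefore assume that $L=\Gamma_\lambda\cS$ with $\cS$ simple.
Since $\Nc$ preserves direct summands, it suffices to treat $\theta L$ for $\theta$ as in \eqref{eq3}.

We may also assume that $\overline{\mu}$ is non-negative. To see this, choose $w\in W$ such that
$w(\overline{\mu}+\varepsilon\rho)$ is non-negative for all small rational $\varepsilon>0$. Then $w$ takes
positive integral roots to positive roots, so $w\lambda$ and $w\mu$ are dominant. Replacing
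$(\lambda,\mu)$ by $(w\lambda,w\mu)$ changes neither the central characters nor the translation functors.

Set $V=\theta\delta_\lambda=\Gamma_\mu\cT$ and $F^kV=F^k(V,N_\mu)$. By Lemma~\ref{lemconv}, we have
$\theta L\cong\Phi(V)$. By Subsection~\ref{s2.5}, we have $N_\mu=N_{\overline{\mu}}$ on $\cT$.
Apply the exact functor $\Gamma_\mu$ to Proposition~\ref{propkey} with $\nu=\overline{\mu}$.
Lemma~\ref{lemconv}\eqref{conv2} then shows that the monodromy filtration of $\Phi(N_\mu)$ is given by
\begin{equation}\label{eq7}
F^k(\theta L)=\im\big(\Phi(F^kV)\to\Phi(V)\big).
\end{equation}

By \eqref{eq2} and Lemma~\ref{lemconv}\eqref{conv1}, the operator $\Nc$ acts on $\theta L$ as
$2\Phi(N_\mu)+\Phi(q)$. By Proposition~\ref{propHL} and \eqref{eq7}, the map $\Phi(q)$ sends $F^k$ to
$F^{k+4}$. Hence $\Nc$ and $2\Phi(N_\mu)$ induce the same maps $\gr^k\to\gr^{k+2}$, so
\eqref{eq7} is also the monodromy filtration of $\Nc$.

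As $\Phi$ is half exact, \eqref{eq7} shows that $\gr^k(\theta L)$ is a subquotient of $\Phi(\gr^kV)$.
By Proposition~\ref{propHL}, the module $\gr^kV$ is a direct sum of modules $\Gamma_\mu\cA$, where $\cA$ is a
simple subquotient of $\cT$. Each $\Phi(\Gamma_\mu\cA)\cong\Gamma_\mu(\cA*\cS)$ is semi-simple by
Theorem~\ref{thmMo}. Thus $\gr^k(\theta L)$ is semi-simple, as claimed.

\subsection{Proof of Theorem~\ref{thm1}\eqref{thm1.2}}\label{s4.4}

We keep the setup of Subsection~\ref{s4.3}, with $\mu=\lambda$, and write $\ch M=\sum_kv^k[\gr^kM]$.
Let $b_x$ be the $\ZZ[v,v^{-1}]$-linear operator $[L]\mapsto\ch\theta_xL$, written on the right.

Let $s\in W_\lambda$ be the reflection in a simple integral root $\alpha$. By \cite{So2}, the functor
$\theta_s$ corresponds to the completion of the bimodule $S(\h)\otimes_{S(\h)^s}S(\h)$. The two actions of
$\nu\in\h$ correspond to $N_\nu$ and $\theta_s(N_\nu)$. Hence there are natural transformations
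$\epsilon:\theta_s\to\mathrm{Id}$ and $\iota:\mathrm{Id}\to\theta_s$ such that, on $\theta_sM$,
\begin{equation}\label{eq8}
N_\nu=\theta_s(N_{s\nu})+(\nu,\alpha^\vee)\,\iota\epsilon.
\end{equation}
Suppose that $L$ is simple and $\theta_sL\neq0$. Translation to the $s$-wall shows that $L$ occurs twice in
$\theta_sL$, that $\theta_s$ kills all other composition factors, and that $\Nc\neq0$ on $\theta_sL$.
By \eqref{eq8}, the image of $\Nc$ is isomorphic to $L$. Therefore
\begin{equation}\label{eq9}
[L]\,b_s=(v+v^{-1})[L]+[\gr^0\theta_sL],\quad\text{ where }\quad\theta_s(\gr^0\theta_sL)=0.
\end{equation}
In particular, $b_s^2=(v+v^{-1})b_s$.

The main step is to show that, for $xs>x$ and $M=\theta_xL$, we have
\begin{equation}\label{eq10}
\ch\theta_sM=(\ch M)\,b_s.
\end{equation}
The module $\theta_sM$ has two filtrations. The first is $F^k=F^k(\theta_sM,\Nc)$. The second is
$P^k=\theta_sF^kM$, which is the monodromy filtration of $\theta_s(\Nc)$.

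To compare them, give $V=\theta_x\delta_\lambda$ its self-dual grading. Since $xs>x$, the graded module
$\theta_sV$ is a sum of self-dual indecomposable tilting modules. By Proposition~\ref{propHL} and uniqueness
of graded lifts, the monodromy filtrations of $V$ and $\theta_sV$ are their grading filtrations.
As $\theta_s$ changes degrees by at most one, we have
$(\theta_sV)_{\geq k+1}\subset\theta_s(V_{\geq k})\subset(\theta_sV)_{\geq k-1}$.
Formula \eqref{eq7} now gives
\begin{equation}\label{eq11}
F^{k+1}\subset P^k\subset F^{k-1},\qquad\theta_s(\Nc)F^k\subset F^{k+2},\qquad N_\nu F^kM\subset F^{k+2}M.
\end{equation}
For the last inclusion, note that $N_\nu$ acts through the center, as $\lambda$ is regular.

Fix a simple module $L'$. Let $Q$ be the exact functor from finite length modules to vector spaces
obtained by dualizing $\Hom({}_-,I)$, where $I$ is an injective envelope of $L'$. The dimension
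of $Q$ is the multiplicity of $L'$. We compare the coefficients of $[L']$ in \eqref{eq10}.

Assume first that $\theta_sL'\neq0$. By \eqref{eq9}, the kernel and the image of $\Nc$ coincide on
$Q(P^k/P^{k+1})=Q(\theta_s\gr^kM)$. By \eqref{eq11}, the filtration induced by $F$ on this space jumps
only in degrees $k-1$, $k$ and $k+1$. Since $\Nc$ raises it by two, we get
$\im\Nc\subset F^{k+1}\subset F^k\subset\ker\Nc$ on this space. So one half of it lies in degree
$k-1$ and the other half in degree $k+1$, as required by \eqref{eq10}.

Assume now that $\theta_sL'=0$. Then $Q(\epsilon)$ and $Q(\iota)$ vanish on all semi-simple modules, in
particular on $\gr^kM$. Thus $Q(\epsilon)$ maps $Q(P^k)$ into $Q(F^{k+1}M)$, and $Q(\iota)$ maps
the latter into $Q(P^{k+2})$. By \eqref{eq8} and \eqref{eq11}, every $N_\nu$, and hence $\Nc$,
maps $Q(P^k)$ into $Q(P^{k+2})$.

So each of the operators $\Nc$ and $\theta_s(\Nc)$ on $Q(\theta_sM)$ raises the monodromy
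filtration of the other by two. An operator which raises the monodromy filtration of a nilpotent matrix
by two lies in the closure of the conjugacy class of this matrix. Our two operators are therefore
conjugate, and $\dim Q(F^k/F^{k+1})=\dim Q(\theta_s\gr^kM)$. Together with \eqref{eq9},
this proves \eqref{eq10}.

For $xs>x$, we have $\underline{H}_x\underline{H}_s=\sum_ym_y\underline{H}_y$ and
$\theta_s\theta_x\cong\bigoplus_y\theta_y^{\oplus m_y}$, with the same non-negative integers $m_y$.
Here $m_{xs}=1$, and all other $y$ which occur satisfy $ys<y<x$. By \eqref{eq10}, we get
$b_xb_s=\sum_ym_yb_y$. Using $b_s^2=(v+v^{-1})b_s$ and induction on length, we then get
$b_yb_s=(v+v^{-1})b_y$ whenever $ys<y$. Thus the linear map $\underline{H}_x\mapsto b_x$ respects
right multiplication by the generators $\underline{H}_s$, and $b_e$ is the identity.
It is therefore an algebra homomorphism, which finishes the proof.

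\section{Structure of translated simple modules}\label{s5}

\subsection{Loewy length}\label{s5.1}

\begin{corollary}\label{cor}
Let $L$ be simple and holonomic, and let $M$ be a non-zero direct summand of $E\otimes L$. Let $n$ be
maximal such that $\Nc^nM\neq0$. Then $n\leq\dim\n_+$, and the Loewy length of $M$ lies between $n+1$
and $2n+1$. In particular, $M$ is semi-simple if and only if $\mathtt{c}$ is diagonalizable on it.
This is always the case if $M$ is multiplicity free.
\end{corollary}

\begin{proof}
The layers of $M$ lie in degrees from $-n$ to $n$, so Theorem~\ref{thm1}\eqref{thm1.1} gives the upper
bound. The lower bound holds as $\Nc$ kills every semi-simple subquotient. In Subsection~\ref{s4.3},
the operator $\Nc$ comes from the augmentation ideal of $C$, whence $n\leq\dim\n_+$.
Finally, if $n>0$, then $\gr^{-n}M\cong\gr^nM$ gives a repeated composition factor.
\end{proof}

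Both bounds are attained for $\mathfrak{sl}_2$ with $E=\CC^2$ and the singular central character.
There $n=1$, and the Loewy length is $3$ for the Verma module and $2$ for a non-degenerate simple
Whittaker module. For $M=E\otimes L$, the number $n$ depends only on $E$ and the annihilator of $L$,
since these determine the annihilator of $M$.

\subsection{Harish-Chandra modules}\label{s5.2}

Let $(\g,K)$ be the Harish-Chandra pair of a real semi-simple group with finite center and finitely many
components. A simple $(\g,K)$-module is a finite direct sum of simple holonomic $\g$-modules.
Conversely, a finite length $(\g,K)$-module which is semi-simple over $\g$ is semi-simple, by averaging over
the component group of $K$. The monodromy filtration is $K$-stable. Hence
Theorem~\ref{thm1}\eqref{thm1.1} and Corollary~\ref{cor} hold for $(\g,K)$-modules as well.

\subsection{Endomorphism algebras in category $\cO$}\label{s5.3}

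Let $L(y)$, for $y\in W$, be the simple modules in the principal block of $\cO$.
In \cite[Subsection~4.8]{KM}, it is proposed to study indecomposability of $\theta_xL(y)$ through the grading on
endomorphism algebras. The following statement shows that only degree zero matters, in any type.
It is a consequence of the relative Hodge-Riemann relations of Elias and Williamson.

\begin{proposition}\label{propend}
Give each $\theta_xL(y)$ its self-dual grading. Then the algebra
$\End\big(\bigoplus_{x,y}\theta_xL(y)\big)$ is positively graded. Moreover, the Loewy length
of a non-zero $\theta_xL(y)$ equals its graded length.
\end{proposition}

\begin{proof}
For a real Soergel bimodule $A$, let $H_y(A)$ be the graded multiplicity space of the indecomposable
bimodule $B_y$ in the perverse cohomology of $A$. As in Proposition~\ref{propHL}, the module
$\theta_xL(y)$ is dual to the complexification of the functor $M_{x,y}:A\mapsto H_y(A\otimes B_{x^{-1}})$.
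Right multiplication by $\rho$ on $A$ induces an operator $N$ of degree two, which commutes with
all natural transformations between these functors.

By \cite[Section~3.1]{EW}, each space $M_{x,y}(B_w)$ satisfies the hard Lefschetz theorem for $N$. It also
carries a non-degenerate form whose Lefschetz forms are definite on the primitive subspaces.
The first property implies that natural transformations of negative degree vanish.

By the construction of the forms, $M_{x,y}$ takes adjoint bimodule maps to adjoint linear maps.
So the adjoint $\varphi^*$ of a degree zero transformation $\varphi:M_{x,y}\to M_{x',y'}$
is again natural. If $\varphi\neq0$, then it is non-zero on some primitive subspace. There
$\varphi^*\varphi$ is non-zero and self-adjoint for a definite form, so it is not nilpotent.
Hence the degree zero part of our algebra has zero radical.

Finally, suppose that $\theta_xL(y)$ has extreme degrees $\pm n$. Then $N^n\neq0$ on this module. The
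algebra of the block is generated in degrees zero and one, see \cite{BGS}, so $N$ lies in the square of its
radical. The Loewy length is thus at least $2n+1$. The grading filtration gives the opposite inequality.
\end{proof}

It follows that a non-zero $\theta_xL(y)$ is indecomposable if and only if its degree zero endomorphisms are
scalars. Also, two such modules have a common direct summand as soon as there is a non-zero homomorphism of
degree zero between them. These results do not decide \cite[Conjecture~2]{KM}.

\subsection{Further questions}\label{s5.4}

It is natural to ask whether Proposition~\ref{propend} extends to holonomic modules in the following form:
does the radical of $\End(E\otimes L)$ consist exactly of the maps which vanish on $\gr(E\otimes L)$?
Our proof of Theorem~\ref{thm1} does not keep track of polarizations and so gives no answer.

By \cite{St}, Theorem~\ref{thm1}\eqref{thm1.1} fails for some non-holonomic simple modules, since a
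noetherian module having a finite filtration with semi-simple layers has finite length. We do not know whether
infinite length is the only obstruction.

\end{document}
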